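\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{xspace}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}
\SetAlgorithmName{Mechanism}{Mechanism}{List of Mechanisms}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\st}{\mathsf{st}}
\newcommand{\qu}{\mathsf{qu}}
\newcommand{\up}[1]{\lceil #1\rceil_2}
\newcommand{\SQ}{\textsc{Stock-\&-Queue}\xspace}

\title{Posted Lotteries in Combinatorial Auctions:\\ A Truthful Constant-Factor Mechanism for Budget-Additive Bidders}
\author{Claude}
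\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Budget-additive valuations are a standard test case for the conflict between incentives and efficient computation in combinatorial auctions. A bidder has a value for each of $m$ items, and her value for a bundle is the sum of these values, capped at a private bound. Without incentives, the optimal welfare can be approximated within $4/3$ in polynomial time. With incentives, the known ratios grow with $m$: a long line of work on posted prices has brought them down to $\mathrm{poly}(\log\log m)$, and the convex rounding mechanism, which gives a constant for other classes of submodular valuations, does not cover this class. We design a polynomial-time, truthful-in-expectation, individually rational $O(1)$-approximation mechanism for budget-additive bidders. It uses no prior, no oracle, and no assumption on the size of the bidders. The mechanism posts a ladder of lotteries. A bidder who could reach her cap many times over is served by a high rung, and so she stops distorting the prices of the lower rungs. Although the ladder has logarithmically many rungs, the losses incurred at its rungs form a geometric series.
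\end{abstract}

\section{Introduction}

A seller owns $m$ items and faces $n$ bidders, each of whom privately knows what every bundle is worth to her. The seller wants an allocation of large \emph{welfare}, i.e., of large total value, and may charge payments so that the bidders have no reason to lie. The VCG mechanism achieves this perfectly, but it has to solve the welfare maximization problem exactly, which is usually NP-hard. Approximation algorithms, on the other hand, are rarely truthful. How much welfare must be given up in order to have both truthfulness and polynomial running time is a basic question of algorithmic mechanism design. It has been studied most intensively for submodular bidders~\cite{LLN06,DNS06}. In this paper we answer it, up to a constant factor and for truthfulness in expectation, for one of the best-known subclasses.\smallskip

\noindent\textbf{Budget-Additive Bidders:}
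A budget-additive bidder adds up her values for the items she receives, until the sum reaches a cap. Such valuations model, e.g., an advertiser who values impressions individually but has no use for exposure beyond a target. They are described by $m+1$ numbers, so communication is not an issue, and the only obstacle to running VCG is computation. The underlying optimization problem, \emph{maximum budgeted allocation}, has a $4/3$-approximation algorithm and is NP-hard to approximate within any factor below $16/15$~\cite{CG10,Sri08}.\smallskip

\noindent\textbf{Truthful Mechanisms:}
Two methods have been tried for this class. The first is to optimize exactly over a restricted range of outcomes. Buchfuhrer et al.~\cite{BDF10} showed that deterministic polynomial-time mechanisms of this kind lose a polynomial factor for budget-additive bidders, unless $\mathrm{NP}\subseteq\mathrm{P/poly}$. By optimizing over a range of lotteries, Dughmi, Roughgarden and Yan~\cite{DRY11} obtained a truthful-in-expectation $\frac{e}{e-1}$-approximation for sums of matroid rank functions. They pointed out, however, that some budget-additive valuations are not of this form.

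The second method is to learn item prices from some of the bidders and post them to the others. In this way Dobzinski~\cite{Dob16} obtained a polynomial-time $O(\sqrt{\log m})$-approximation for budget-additive bidders. Assadi and Singla~\cite{AS19} improved the ratio to $O((\log\log m)^3)$, and Assadi, Kesselheim and Singla~\cite{AKS21} to $O((\log\log m)^2)$. The last two papers both identify $\Omega(\log\log m)$ as the apparent limit of their approach.\smallskip

Whether a constant ratio is achievable for submodular bidders has been asked repeatedly~\cite{DD09,Dob11,AS19,AKS21}. The budget-additive case has also been singled out as a candidate for a computational impossibility result~\cite{Dob11}. To the best of our knowledge, no polynomial-time mechanism with a constant ratio was known for it, even if truthfulness is only required in expectation.

\subsection{Our Contributions}

We show that a constant ratio is achievable. Specifically:
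\begin{itemize}[leftmargin=*,itemsep=3pt,topsep=3pt]
\item We present \SQ (Mechanism~\ref{mech}), a polynomial-time, truthful-in-expectation and individually rational $O(1)$-approximation mechanism for budget-additive bidders (Section~\ref{sec:mech}, Theorem~\ref{thm:main}). All item values and all caps are private. Truthfulness is exact, and the running time is polynomial in the worst case. As the optimization problem is APX-hard, the ratio is best possible up to the value of the constant, unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

\item We introduce a way of refining prices over many rounds without losing a factor that depends on the number of rounds (Section~\ref{sec:key}). Earlier price-learning mechanisms implement one round chosen at random. We instead offer all rounds, which we call \emph{tiers}, to each buyer simultaneously, and she picks one. The tiers use geometrically decreasing fractions of the supply and of the bidders. A tiny fraction of the supply suffices to remove the bidders who inflate prices by a huge factor, because such bidders reach their caps on a tiny fraction of what they bid on.
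\end{itemize}
The result has two limitations. First, the mechanisms of~\cite{Dob16,AS19,AKS21} are universally truthful and work for all XOS valuations given demand queries, whereas ours is truthful in expectation and relies on the form of budget-additive valuations. Second, our constant is $2^{48}$. We chose the parameters to make the proof easy to verify, and we make no claim of practicality.

\subsection{Further Related Work}

Andelman and Mansour~\cite{AM04} gave an $\frac{e}{e-1}$-approximation algorithm for maximum budgeted allocation. The ratio $4/3$ was obtained independently by Chakrabarty and Goel~\cite{CG10} and by Srinivasan~\cite{Sri08}. These algorithms take the valuations as given and do not address incentives.

Lavi and Swamy~\cite{LS11} gave a general method for designing truthful-in-expectation mechanisms from linear programs, which yields a ratio of $O(\sqrt m)$ for general valuations. For submodular valuations, Dughmi and Vondr\'ak~\cite{DV11} ruled out constant-factor truthful-in-expectation mechanisms that use polynomially many value queries. Dobzinski and Vondr\'ak~\cite{DV12} proved a computational analogue for a succinctly represented family of submodular valuations. Our theorem shows that this hardness does not extend to the budget-additive family. With demand queries, polylogarithmic ratios go back to Dobzinski, Nisan and Schapira~\cite{DNS06}. For very recent progress on universally truthful mechanisms, both with and without samples of the valuations, see Rubinstein and Singla~\cite{RS26}.

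Several of our ingredients are known. Setting prices with a random sample of bidders who receive nothing, and splitting the welfare into revenue and utility along the supporting prices of an optimal allocation, are standard~\cite{DNS06,FGL15}. Using a fresh group of bidders for each refinement of the prices comes from~\cite{Dob16,AS19,AKS21}. The symmetry argument of Lemma~\ref{lem:queue} is the one familiar from secretary problems; see, e.g., \cite{KRTV13}. Finally, Dobzinski~\cite{Dob16} observed that the demand of a budget-additive bidder, although NP-hard to compute in general, is tractable at suitably structured prices. Lemma~\ref{lem:demand} is a version of this observation.

\section{Model and Preliminaries}

We fix the model in Section~\ref{sec:model}. Sections~\ref{sec:demand} and~\ref{sec:shares} describe two tools that keep our mechanism polynomial. We write $[k]=\{1,\dots,k\}$, and $x(T)=\sum_{j\in T}x_j$ for a vector $x$ and a set $T$.

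\subsection{Basic Model}\label{sec:model}

There is a set $M$ of $m$ indivisible items and a set $N$ of $n$ bidders. An allocation gives the bidders pairwise disjoint bundles.

\smallskip\noindent\textbf{Valuation Functions:}
Bidder $i$ has a private cap $B_i\ge0$ and private item values $a_{ij}\ge 0$, all rational and given in binary. Her value for a bundle $T\subseteq M$ is
\[
v_i(T)=\min\Big\{B_i,\ \sum_{j\in T}a_{ij}\Big\}.
\]
Replacing $a_{ij}$ by $\min\{a_{ij},B_i\}$ does not change $v_i$, so we assume that $a_{ij}\le B_i$. The cap limits the value and not the payment: the utility of bidder $i$ is her value minus her payment.

\smallskip\noindent\textbf{Mechanisms:}
A randomized mechanism receives a report of the cap and the item values from each bidder, and outputs an allocation and payments. We require two properties.
\begin{itemize}[leftmargin=*,itemsep=3pt,topsep=3pt]
\item \emph{Truthfulness in expectation:} For any reports of the others, each bidder maximizes her expected utility by reporting her true valuation. The expectation is over the coins of the mechanism.
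\item \emph{Individual rationality:} For every outcome of the coins, payments are non-negative and a truthful bidder has non-negative utility.
\end{itemize}

\noindent\textbf{Benchmark:}
Let $\OPT$ be the maximum welfare $\sum_i v_i(T_i)$ of an allocation. A mechanism is an \emph{$\alpha$-approximation} if its expected welfare under truthful reports is at least $\OPT/\alpha$ on every instance.

For the analysis, assume that $\OPT>0$ and fix an optimal allocation $(O_i)_{i\in N}$. For $j\in O_i$ we call $o(j)=i$ the \emph{owner} of $j$. If $v_i(O_i)>0$, we set
\[
q_j=a_{ij}\cdot\frac{v_i(O_i)}{\sum_{j'\in O_i}a_{ij'}}\qquad\text{for } j\in O_i,
\]
and all other items get $q_j=0$. Let $M^*=\{j\in M: q_j\ge \OPT/(2m)\}$.

\begin{fact}\label{fact:q}
It holds that $q(M^*)\ge\OPT/2$, that $v_i(T)\ge q(T)$ for all $T\subseteq O_i$, and that $a_{ij}\le 2m\,q_j$ for all $i\in N$ and $j\in M^*$.
\end{fact}

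Indeed, $q(M)=\OPT$ and the items outside $M^*$ contribute at most half of it. For $T\subseteq O_i$, the sum $q(T)$ is at most both $\sum_{j\in T}a_{ij}$ and $B_i$. Finally, $a_{ij}=v_i(\{j\})\le\OPT$.

\subsection{Demand Sets}\label{sec:demand}

A \emph{catalog} is a set $C\subseteq M$ with a price $p_j\ge0$ for each $j\in C$. A \emph{demand set} of bidder $i$ is a set $T\subseteq C$ that maximizes $v_i(T)-p(T)$. For $x>0$, let $\up{x}$ be the smallest number of the form $2^e$, $e\in\mathbb Z$, that is at least $x$, and let $\up{0}=0$. Thus $x\le\up{x}\le2x$. All our prices are rounded in this way, for the following reason.

\begin{lemma}\label{lem:demand}
Given a budget-additive valuation $v_i$ and a catalog in which each price is zero or an integer power of two, one can compute in polynomial time a demand set that contains only items $j$ with $a_{ij}>p_j$.
\end{lemma}

The proof is in Appendix~\ref{app:demand}. From now on, \emph{the} demand set of a bidder is the set returned by this deterministic algorithm.

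\subsection{Dividing Items into Shares}\label{sec:shares}

We use lotteries to make the items behave as if they were divisible. Let $\mathcal L$ be a set of \emph{labels} with \emph{masses} $\nu(\ell)>0$ that sum to at most $1$. Suppose that all masses are multiples of $1/L$, where $L\ge m$ is a power of two.

Identify the items with distinct elements of the field $\mathbb F_L$, and choose disjoint blocks of the field, one of size $L\nu(\ell)$ for each label $\ell$. A \emph{scenario} is a pair $\omega=(\omega_1,\omega_2)\in\mathbb F_L^2$. In scenario $\omega$, item $j$ carries the label $\phi_\omega(j)$ whose block contains $\omega_1j+\omega_2$, or a null label if there is no such block. The values of a random affine map at two distinct points are independent and uniform, which gives the following.

\begin{fact}\label{fact:hash}
For a uniformly random scenario $\omega$, the labels $\phi_\omega(j)$, $j\in M$, are pairwise independent, and $\Pr_\omega[\phi_\omega(j)=\ell]=\nu(\ell)$ for all $j\in M$ and $\ell\in\mathcal L$.
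\end{fact}

We call a pair $(j,\ell)$ a \emph{share} of item $j$. There are only $L^2$ scenarios, so expectations over $\omega$ can be computed exactly by enumeration.

\section{A Truthful Mechanism for Budget-Additive Bidders}\label{sec:mech}

We describe the mechanism in Section~\ref{sec:describe} and derive all of its properties there, assuming one statement about the quality of its prices. That statement is proved in Section~\ref{sec:key}.

\subsection{A Ladder of Posted Lotteries}\label{sec:describe}

If the bidders were additive, a good price for an item would be its highest value in a random sample of bidders. Caps make this price far too high, because one sampled bidder may have high values for many more items than she can use. We cannot simply ignore such bidders. If similar bidders are among the buyers, they will take underpriced items that are worth much more to someone else. Our mechanism gives these bidders something that they like better, and only then ignores them.

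To this end we set up tiers $R,R-1,\dots,0$. Each tier is a lottery over catalogs, and higher tiers are delivered with slightly higher probability. A bidder who obtains nearly her full cap as utility in a high tier therefore has no interest in any lower tier, whatever its prices. The prices of a tier are computed from a sample of its own, using only the sampled bidders who may still be interested in it.

Each tier has two kinds of supply. \emph{Queue shares} are offered at the current highest sampled value. Few buyers beat this value, so queue shares rarely run out. \emph{Stock shares} are released in equal installments, one per buyer, at a discount on the current highest sampled value. A stock share keeps its price and stays on offer until it is taken. This matters because the set of interested bidders changes as supply is used up, so that prices may move over a wide range during the auction.

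\smallskip\noindent\textbf{Parameters:}
Let $R=\lceil\log_2(2m)\rceil$. We add dummy bidders with cap zero so that $n$ is a power of two and $n\ge2^{R+3}$, and we set $h=n/4$. For $r=0,\dots,R$, let
\[
\eps_r=2^{-r-1},\qquad \pi_r=1-\eps_r,\qquad K_r=2^{2r+7},\qquad
\Gamma_r=\begin{cases}2^{36}&\text{if }r=0,\\ 2^8/\eps_r&\text{if }r\ge1.\end{cases}
\]
Tier $r$ has $h$ \emph{stock labels} $\st(r,t)$, $t\in[h]$, each of mass $\eps_r/(2h)$. It also has $K_r$ \emph{queue labels} $\qu(r,k)$, $k\in[K_r]$, each of mass $\eps_r/(2K_r)$. The total mass is $\sum_r\eps_r<1$, and we use the scenarios of Section~\ref{sec:shares} with $L=2\max\{h,K_R\}/\eps_R$.

\smallskip\noindent\textbf{Active Bidders:}
The mechanism has $h$ steps, one for each buyer. In step $t$ it builds a catalog $C^r_t(\omega)$ for each tier $r$ and each scenario $\omega$. For \emph{any} bidder $i\in N$, whether or not she is a buyer, define
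\[
u^r_t(i)=\E_\omega\Big[\max_{T\subseteq C^r_t(\omega)}\big(v_i(T)-p(T)\big)\Big]\in[0,B_i],
\]
where $p$ denotes the prices of the catalog $C^r_t(\omega)$. The set of bidders who are \emph{active} in tier $r$ at step $t$ is
\begin{equation}\label{eq:active}
A^r_t=\big\{i\in N:\ \pi_{r'}\,u^{r'}_t(i)<\pi_rB_i\ \text{ for all tiers } r'>r\big\}.
\end{equation}
In particular $A^R_t=N$, and $A^r_t$ depends only on the catalogs of the tiers above $r$. The full description is given in Mechanism~\ref{mech}, where all quantities are computed from the reports and the maximum of an empty set is zero.

\begin{algorithm}[t]
\caption{\SQ}\label{mech}
Order the bidders uniformly at random. Going through this order, form disjoint \emph{samples} $S_0,\dots,S_R$ with $|S_r|=\eps_rh$, and let the next $h$ bidders be the \emph{buyers} $b_1,\dots,b_h$.\;
Set $k^r_j=0$ and $Z^r(\omega)=\emptyset$ for all tiers $r$, items $j$ and scenarios $\omega$.\;
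\For{$t=1,\dots,h$}{
  \For{$r=R,\dots,0$}{
    For each item $j$, set $y^r_{jt}=\max\{a_{ij}: i\in S_r\cap A^r_t\}$.\;
    For each scenario $\omega$, let the catalog $C^r_t(\omega)$ consist of\linebreak
    (a) every $j\notin Z^r(\omega)$ with $\phi_\omega(j)=\st(r,s)$ for some $s\le t$, at price $\up{y^r_{js}/\Gamma_r}$;\linebreak
    (b) every $j$ with $k^r_j<K_r$ and $\phi_\omega(j)=\qu(r,k^r_j+1)$, at price $\up{y^r_{jt}}$.\;
    For each scenario $\omega$, let $D^r_t(\omega)$ be the demand set of $b_t$ in $C^r_t(\omega)$.\;
  }
  \For{$r=R,\dots,0$}{
    \If{$\pi_ru^r_t(b_t)>\pi_{r'}u^{r'}_t(b_t)$ for all tiers $r'>r$\label{line:book}}{
      Buyer $b_t$ \emph{books} tier $r$: set $r_t=r$, and add $D^r_t(\omega)$ to $Z^r(\omega)$ for every $\omega$.\;
    }
    \If{$b_t\in A^r_t$}{
      Increase $k^r_j$ by one for every item $j$ with $a_{b_tj}>y^r_{jt}$.\label{line:count}\;
    }
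  }
}
Draw a scenario $\omega$ uniformly at random. For each $t$, with probability $\pi_{r_t}$ give buyer $b_t$ the bundle $D^{r_t}_t(\omega)$ and charge her its catalog price. In all other cases a bidder receives nothing and pays nothing.\label{line:draw}\;
\end{algorithm}

Every buyer books tier $R$, and she may book several more, but only the lowest of these is delivered. Her other bookings are not returned to the catalogs. This waste is deliberate, as it makes each tier independent of the tiers below it.

\begin{theorem}\label{thm:main}
\SQ is a truthful-in-expectation, individually rational $2^{48}$-approximation mechanism for budget-additive bidders, and it runs in time polynomial in the size of the input.
\end{theorem}

For the running time, note that we add $O(n+m)$ dummy bidders and that $R=O(\log m)$. Hence $L$ is polynomial in the original $n$ and $m$. The mechanism computes at most one demand set for each bidder, step, tier and scenario, and Lemma~\ref{lem:demand} applies to each of these computations. The remaining claims are established by the lemmata below.

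The updates of tier $r$ in step $t$ involve only the buyer $b_t$, the sample $S_r$, and the tiers $r'\ge r$. An induction on $t$, and within a step on decreasing $r$, therefore gives the following.

\begin{fact}\label{fact:dep}
The tier-$r$ catalogs of step $t$, the values $y^r_{jt}$, and the counters $k^r_j$ at the start of step $t$ are determined by the reports of the bidders in $S_r,\dots,S_R$ and of $b_1,\dots,b_{t-1}$. Consequently, for a fixed instance, the set $A^r_t$ is determined by $S_{r+1},\dots,S_R$ and $b_1,\dots,b_{t-1}$.
\end{fact}

We first check that the output is an allocation.

\begin{lemma}\label{lem:feasible}
Fix the order of the bidders and a scenario $\omega$. The booked bundles $D^r_t(\omega)$, over all steps and tiers, are pairwise disjoint. Under truthful reports, the bundles booked in any one tier have total price at most $\OPT$.
\end{lemma}

\begin{proof}
An item $j$ has a single label in scenario $\omega$, so it appears in the catalogs of at most one tier $r$. If its label is a stock label, then it enters $Z^r(\omega)$ when it is booked, and it is never offered again.

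Suppose instead that its label is $\qu(r,k)$, so that it is offered only while $k^r_j=k-1$. Suppose that $b_t$ books a bundle containing $j$. The condition in line~\ref{line:book}, together with $u^r_t(b_t)\le B_{b_t}$, shows that $b_t\in A^r_t$. By Lemma~\ref{lem:demand}, $a_{b_tj}>\up{y^r_{jt}}\ge y^r_{jt}$. Hence $k^r_j$ increases in line~\ref{line:count}, and again $j$ is never offered afterwards.

For the second claim, the bundles booked in one tier are disjoint and belong to distinct buyers, so their total value is at most $\OPT$. The price of a demand set is at most its value.
\end{proof}

\begin{lemma}\label{lem:truthful}
\SQ is truthful in expectation and individually rational. For any fixed order of the bidders, a truthful buyer $b_t$ has expected utility $\max_r\pi_ru^r_t(b_t)$.
\end{lemma}

\begin{proof}
Fix the order, which does not depend on the reports. A bidder who is not a buyer has utility zero whatever she reports.

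Consider the buyer $b_t$. By Fact~\ref{fact:dep}, her report has no effect on the catalogs of step $t$. Any report results in some tier $r$ and, for each $\omega$, some subset of $C^r_t(\omega)$, which she receives at its catalog price with probability $\pi_r$. Later steps do not change these objects, and $\omega$ is drawn uniformly at the end. Her expected utility is therefore at most $\max_r\pi_ru^r_t(b_t)$, evaluated at her true valuation.

Now suppose that she is truthful, and let $r^*$ be the largest tier attaining this maximum. Then she books $r^*$ and no lower tier, so $r_t=r^*$. As she is assigned her demand set in every scenario, she attains the maximum. Finally, prices are non-negative and a demand set never has negative utility.
\end{proof}

From now on the reports are truthful. The next definition describes the situation in which tier $0$ is able to extract a constant fraction of $q_j$.

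\begin{definition}\label{def:ready}
An item $j\in M^*$ is \emph{ready} at step $t$ if
\begin{enumerate}[(i),itemsep=1pt,topsep=3pt]
\item $y^0_{jt}\le2^{34}q_j$;
\item $k^0_j<K_0$ at the start of step $t$;
\item the owner $o(j)$ is in no sample and is not one of $b_1,\dots,b_{t-1}$.
\end{enumerate}
\end{definition}

Condition (i) is the difficult one, and the tiers above $0$ exist only to secure it. The following lemma is the core of the analysis.

\begin{lemma}\label{lem:key}
Over the random order of the bidders,
\[
\sum_{t=1}^{h/2}\ \sum_{j\in M^*}q_j\Pr[\,j\text{ is ready at step }t\,]\ \ge\ \frac{h\cdot\OPT}{10}.
\]
\end{lemma}

Before proving it, we show that it implies the approximation guarantee.

\begin{lemma}\label{lem:welfare}
The expected welfare of \SQ is at least $2^{-48}\,\OPT$.
\end{lemma}

\begin{proof}
Given the order and a scenario $\omega$, we assign to each $j\in M^*$ a \emph{credit} $c_j(\omega)$, which is the sum of two terms. The first term is $q_j/2$ if the owner of $j$ is some buyer $b_s$ and $j$ appears in $C^0_s(\omega)$ at a price of at most $q_j/2$. The second term is the price of $j$ if $j$ belongs to a bundle booked in tier $0$ in scenario $\omega$. Each term is zero when its condition fails.

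Fix the order. By Fact~\ref{fact:q}, a buyer $b_s$ who takes all of her items that receive the first term obtains a utility of at least the sum of these terms. So this sum is at most $u^0_s(b_s)$ in expectation over $\omega$. By Lemma~\ref{lem:truthful}, her expected utility is at least $\pi_0u^0_s(b_s)=u^0_s(b_s)/2$. Moreover, a buyer who books tier $0$ has $r_s=0$, so the second terms are collected as revenue with probability $\pi_0=1/2$. Welfare is utility plus revenue, and thus
\begin{equation}\label{eq:credit}
\E[\text{welfare}]\ \ge\ \frac12\sum_{j\in M^*}\E[c_j].
\end{equation}

Fix $j\in M^*$ and $t\le h/2$, and condition on the samples and on $b_1,\dots,b_{t-1}$. By Fact~\ref{fact:dep}, this determines $y^0_{jt}$ and whether $j$ is ready at step $t$. Suppose that it is ready. Then the owner occupies each remaining position of the order with probability at least $1/n=1/(4h)$. There are two cases.\smallskip

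\noindent\underline{Case 1:} $y^0_{jt}\le q_j/4$. Let $\mathcal E_t$ be the event that $o(j)=b_t$ and that $j$ carries the queue label on offer in tier $0$ at step $t$. This label exists by (ii), and its mass is $\eps_0/(2K_0)=2^{-9}$. So $\mathcal E_t$ has conditional probability at least $2^{-11}/h$. When it occurs, $j$ is offered to its owner at price $\up{y^0_{jt}}\le q_j/2$, and so $c_j\ge q_j/2$.\smallskip

\noindent\underline{Case 2:} $y^0_{jt}>q_j/4$. Let $\mathcal E_t$ be the event that $o(j)\in\{b_t,\dots,b_h\}$ and that $\phi_\omega(j)=\st(0,t)$. Its conditional probability is at least $\frac18\cdot\frac1{4h}=2^{-5}/h$. When it occurs, the price of $j$ is $\up{2^{-36}y^0_{jt}}$, which lies in $[2^{-38}q_j,\ q_j/2]$ by (i) and the definition of this case. Either $j$ is booked at this price before its owner's step, or it is offered to its owner at this price. In both situations $c_j\ge2^{-38}q_j$.\smallskip

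If $j$ is not ready at step $t$, let $\mathcal E_t$ be the empty event. The events $\mathcal E_1,\dots,\mathcal E_{h/2}$ are pairwise disjoint: two events from Case~1 require different positions of the owner, and any other two require different labels of $j$. Therefore
\[
\E[c_j]\ \ge\ \sum_{t=1}^{h/2}\E\big[c_j\one_{\mathcal E_t}\big]\ \ge\ \frac{2^{-43}}{h}\sum_{t=1}^{h/2}q_j\Pr[\,j\text{ is ready at step }t\,].
\]
By \eqref{eq:credit} and Lemma~\ref{lem:key}, the expected welfare is at least $2^{-44}\,\OPT/10\ge2^{-48}\,\OPT$.
\end{proof}

Theorem~\ref{thm:main} follows from Lemmata~\ref{lem:feasible}, \ref{lem:truthful} and~\ref{lem:welfare}, once Lemma~\ref{lem:key} is established.

\subsection{Bounding the Prices of the Lowest Tier}\label{sec:key}

We need three auxiliary statements for Lemma~\ref{lem:key}. The first says that queues are rarely exhausted. Call an item $j$ \emph{safe} if $k^r_j<K_r$ for every tier $r$ at the end of the mechanism. Counters never decrease, so a safe item has a queue share on offer in every tier at every step.

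\begin{lemma}\label{lem:queue}
Every item is safe with probability at least $1-2^{-5}$.
\end{lemma}

\begin{proof}
Fix an item $j$, a tier $r$ and a step $t$. Condition on $S_{r+1},\dots,S_R$, on $b_1,\dots,b_{t-1}$, and on the unordered set $P=S_r\cup\{b_t\}$. By Fact~\ref{fact:dep}, this determines $A^r_t$, while $b_t$ is a uniformly random member of $P$.

The counter $k^r_j$ increases in step $t$ only if $b_t\in A^r_t$ and $b_t$ has a strictly higher value for $j$ than every other member of $P\cap A^r_t$. At most one member of $P$ has this property, so the probability is at most $1/|P|<1/(\eps_rh)$.

Summing over $t$, the final value of $k^r_j$ has expectation at most $1/\eps_r=2^{r+1}$. By Markov's inequality, it reaches $K_r$ with probability at most $2^{-r-6}$. A union bound over $r\ge0$ completes the proof.
\end{proof}

The other two statements hold for every fixed order of the bidders. The next one is where we use that valuations are additive below their caps. A bidder who remains active below tier $r$ cannot have been offered much more than her cap, at low prices, in tier $r$. Thus only a bounded amount of cheap supply can be attributed to such bidders.

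\begin{lemma}\label{lem:abundance}
Fix the order of the bidders and a tier $r\ge1$, and write $\eps=\eps_r$. Let $w_j\ge0$ be weights on the items. Let $I$ be a set of bidders and let $(X_i)_{i\in I}$ be pairwise disjoint sets of shares. Write $T_i(\omega)=\{j:(j,\phi_\omega(j))\in X_i\}$. Suppose that each $i\in I$ has a step $t_i$ such that
\begin{enumerate}[(a),itemsep=1pt,topsep=3pt]
\item $i\in A^{r-1}_{t_i}$;
\item $w_j\le a_{ij}$ for every share $(j,\ell)\in X_i$;
\item in every scenario $\omega$, each $j\in T_i(\omega)\cap C^r_{t_i}(\omega)$ has price at most $\eps w_j/4$ in that catalog.
\end{enumerate}
Let $G_i(\omega)=w\big(T_i(\omega)\setminus C^r_{t_i}(\omega)\big)$. Then
\[
\sum_{i\in I}\ \sum_{(j,\ell)\in X_i}w_j\,\nu(\ell)\ \le\ \frac{16}{\eps}\Big(3\,\OPT+\E_\omega\Big[\sum_{i\in I}G_i(\omega)\Big]\Big).
\]
\end{lemma}

\begin{proof}
All probabilities in this proof are over $\omega$. For $i\in I$, let $W_i=w(T_i(\omega))$ and $\mu_i=\E[W_i]$, so that the left-hand side equals $\sum_i\mu_i$. We may discard the bidders with $\mu_i=0$. By (a) and \eqref{eq:active} we have $B_i>0$. By Fact~\ref{fact:hash}, $W_i$ is a sum of pairwise independent terms, and by (b) each term lies in $[0,B_i]$. Hence
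\begin{equation}\label{eq:var}
\mathrm{Var}[W_i]\le B_i\mu_i.
\end{equation}

We first show that, for every $i\in I$,
\begin{equation}\label{eq:single}
\mu_i\le\frac{16}{\eps}\big(\min\{B_i,\mu_i\}+\E[G_i]\big).
\end{equation}
This is clear if $\mu_i\le16B_i/\eps$, so assume the opposite. Let $\rho=\Pr[W_i-G_i<B_i]$. In a scenario with $W_i-G_i\ge B_i$, take an inclusion-minimal subset of $T_i(\omega)\cap C^r_{t_i}(\omega)$ of weight at least $B_i$. Its weight is at most $2B_i$. Its value to $i$ is $B_i$ by (b), and its price is at most $\eps B_i/2$ by (c). It follows that
\[
u^r_{t_i}(i)\ \ge\ (1-\rho)(1-\eps/2)B_i\ \ge\ (1-\rho-\eps/2)B_i.
\]
On the other hand, (a) and \eqref{eq:active} give
\[
u^r_{t_i}(i)\ <\ \frac{\pi_{r-1}}{\pi_r}B_i\ =\ \frac{1-2\eps}{1-\eps}B_i\ \le\ (1-\eps)B_i.
\]
Therefore $\rho>\eps/2$. Since $B_i\le\mu_i/4$, the event $W_i-G_i<B_i$ implies that $W_i<\mu_i/2$ or $G_i>\mu_i/4$. Chebyshev's inequality with \eqref{eq:var}, and Markov's inequality, now yield
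\[
\frac\eps2\ <\ \rho\ \le\ \frac{4B_i}{\mu_i}+\frac{4\,\E[G_i]}{\mu_i}\ \le\ \frac\eps4+\frac{4\,\E[G_i]}{\mu_i}.
\]
So $\mu_i\le16\,\E[G_i]/\eps$, which proves \eqref{eq:single}.

It remains to show that $\sum_i\min\{B_i,\mu_i\}\le3\,\OPT$. By (b), we have $v_i(T_i(\omega))\ge\min\{B_i,W_i\}\ge B_iW_i/(B_i+W_i)$. By the Cauchy--Schwarz inequality and \eqref{eq:var},
\[
\mu_i^2\ \le\ \E\Big[\frac{W_i}{B_i+W_i}\Big]\cdot\E\big[W_i(B_i+W_i)\big]\ \le\ \E\Big[\frac{W_i}{B_i+W_i}\Big]\cdot\big(2B_i\mu_i+\mu_i^2\big).
\]
Thus $\E[v_i(T_i(\omega))]\ge B_i\mu_i/(2B_i+\mu_i)\ge\min\{B_i,\mu_i\}/3$. The sets $X_i$ are disjoint, so in every scenario the bundles $T_i(\omega)$ form an allocation, and their total value is at most $\OPT$. Summing \eqref{eq:single} over $i$ gives the lemma.
\end{proof}

We can now measure the progress made by one tier. Let $\Lambda_r=2^{34+5r}$. For $j\in M^*$ and $t\in[h]$, call the pair $(j,t)$ \emph{$r$-good} if
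\[
a_{ij}\le\Lambda_rq_j\qquad\text{for all } i\in A^r_t.
\]
For $r\ge1$, let $F_r$ be the set of pairs $(j,t)\in M^*\times[h]$ such that $j$ is safe and $(j,t)$ is $r$-good but not $(r-1)$-good. These are the pairs on which tier $r$ fails to improve the bound by a factor of $32$.

\begin{lemma}\label{lem:tier}
For every order of the bidders and every tier $r\ge1$,
\[
\sum_{(j,t)\in F_r}q_j\ \le\ 2^{-r-7}\,h\cdot\OPT.
\]
\end{lemma}

\begin{proof}
Write $\eps=\eps_r$ and set $w_j=\Lambda_{r-1}q_j$. Each pair $(j,t)\in F_r$ is not $(r-1)$-good, so we can choose a \emph{witness} $i(j,t)\in A^{r-1}_t$ whose value for $j$ exceeds $w_j$. The pair is $r$-good, so
\begin{equation}\label{eq:y}
y^r_{jt}\le\Lambda_rq_j=32\,w_j.
\end{equation}
We split $F_r$ into two parts according to the size of $y^r_{jt}$, and apply Lemma~\ref{lem:abundance} to each.\smallskip

\noindent\underline{Case 1:} The set $F'$ of pairs with $y^r_{jt}\le\eps w_j/8$. Here we use the queue shares, one step at a time. Fix $t$. For each $(j,t)\in F'$, item $j$ is safe, so one of its queue shares is on offer in tier $r$ at step $t$. Put this share in $X_{i(j,t)}$, and take $t_i=t$ for all witnesses.

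Conditions (a) and (b) of Lemma~\ref{lem:abundance} hold by the choice of the witnesses. Condition (c) holds because the price is $\up{y^r_{jt}}\le\eps w_j/4$. The item is in the catalog whenever it carries this label, so $G_i=0$ for all $i$. Each share has mass $\eps/(2K_r)$, and the lemma gives
\[
\sum_{j:(j,t)\in F'}w_j\ \le\ \frac{2K_r}{\eps}\cdot\frac{48}{\eps}\,\OPT\ \le\ 2^{4r+16}\,\OPT.
\]
Summing over $t$, we obtain $\sum_{(j,t)\in F'}w_j\le2^{4r+16}\,h\cdot\OPT$.\smallskip

\noindent\underline{Case 2:} The set $F''$ of pairs with $y^r_{jt}>\eps w_j/8$. Here we use the stock shares of all steps at once. For each $(j,t)\in F''$, put the share $(j,\st(r,t))$ in $X_{i(j,t)}$. Distinct pairs give distinct shares. For each witness $i$, let $t_i$ be the \emph{last} step $t$ such that $i=i(j,t)$ for some $(j,t)\in F''$. Conditions (a) and (b) hold as before.

The share $(j,\st(r,t))$ has the same price at every step from $t$ on. By \eqref{eq:y}, the definition of this case, and $\Gamma_r=2^8/\eps$, this price satisfies
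\begin{equation}\label{eq:price}
2^{-11}\eps^2\,w_j\ \le\ \up{y^r_{jt}/\Gamma_r}\ \le\ \eps w_j/4.
\end{equation}
The upper bound is condition (c).

All shares of $X_i$ have been released by step $t_i$. So an item of $T_i(\omega)$ is missing from $C^r_{t_i}(\omega)$ only if it was booked in tier $r$ in scenario $\omega$. The sets $T_i(\omega)$ are disjoint. Hence the lower bound in \eqref{eq:price} and Lemma~\ref{lem:feasible} give $\sum_iG_i(\omega)\le2^{11}\eps^{-2}\,\OPT$ in every scenario. Each share has mass $\eps/(2h)$, and Lemma~\ref{lem:abundance} gives
\[
\sum_{(j,t)\in F''}w_j\ \le\ \frac{2h}{\eps}\cdot\frac{16}{\eps}\Big(3+\frac{2^{11}}{\eps^2}\Big)\OPT\ \le\ \frac{2^{17}}{\eps^4}\,h\cdot\OPT\ =\ 2^{4r+21}\,h\cdot\OPT.
\]

Together, the two cases show that $\sum_{(j,t)\in F_r}w_j\le2^{4r+22}\,h\cdot\OPT$. Dividing by $\Lambda_{r-1}=2^{5r+29}$ proves the lemma.
\end{proof}

It remains to add up the losses of all tiers.

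\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $j\in M^*$ and $t\le h/2$. By Fact~\ref{fact:q} and $\Lambda_R\ge2m$, the pair $(j,t)$ is $R$-good. Suppose that $j$ is safe and that $(j,t)$ belongs to none of $F_1,\dots,F_R$. Then, descending from $r=R$, the pair is $r$-good for every $r$, and in particular $0$-good. This implies $y^0_{jt}\le\Lambda_0q_j=2^{34}q_j$. So conditions (i) and (ii) of Definition~\ref{def:ready} hold.

The samples and the buyers occupy at most $2h=n/2$ positions, so condition (iii) fails with probability at most $1/2$. Using Lemma~\ref{lem:queue}, we get
\[
\Pr[\,j\text{ is ready at step }t\,]\ \ge\ \frac12-\frac1{32}-\sum_{r=1}^R\Pr[(j,t)\in F_r].
\]
We multiply by $q_j$ and sum over $j\in M^*$ and $t\le h/2$. By Lemma~\ref{lem:tier} and Fact~\ref{fact:q}, the result is at least
\[
\frac{15}{32}\cdot\frac h2\cdot q(M^*)-\sum_{r\ge1}2^{-r-7}\,h\cdot\OPT\ \ge\ \Big(\frac{15}{128}-\frac1{128}\Big)h\cdot\OPT\ \ge\ \frac{h\cdot\OPT}{10}.\qedhere
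\]
\end{proof}

\section{Conclusion and Future Work}

We have shown that, for budget-additive bidders, requiring truthfulness in expectation together with polynomial running time costs only a constant factor in welfare. Three questions remain open.

The first is whether a universally truthful mechanism can do the same. Our mechanism is truthful for every fixed order of the bidders, but it needs the expectation over the draw in line~\ref{line:draw}. In particular, the delivery probabilities $\pi_r$ are what keeps a well-served bidder away from the lower tiers, and we do not know a deterministic substitute for them.

The second is the right constant. Ours is far from the algorithmic ratio of $4/3$, and we are not aware of any separation between algorithms and truthful-in-expectation mechanisms for this class.

The third is how far the method extends. We used that a bidder is either close to her cap or behaves almost additively. Valuations that are concave functions of an additive function have no such sharp transition, and they are a natural next class to consider.

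\begin{thebibliography}{99}
\small

\bibitem{AM04} N.~Andelman and Y.~Mansour. Auctions with budget constraints. In \emph{SWAT}, 2004.

\bibitem{AKS21} S.~Assadi, T.~Kesselheim, and S.~Singla. Improved truthful mechanisms for subadditive combinatorial auctions: Breaking the logarithmic barrier. In \emph{SODA}, 2021. arXiv:2010.01420.

\bibitem{AS19} S.~Assadi and S.~Singla. Improved truthful mechanisms for combinatorial auctions with submodular bidders. In \emph{FOCS}, 2019. arXiv:1911.02716.

\bibitem{BDF10} D.~Buchfuhrer, S.~Dughmi, H.~Fu, R.~Kleinberg, E.~Mossel, C.~Papadimitriou, M.~Schapira, Y.~Singer, and C.~Umans. Inapproximability for VCG-based combinatorial auctions. In \emph{SODA}, 2010.

\bibitem{CG10} D.~Chakrabarty and G.~Goel. On the approximability of budgeted allocations and improved lower bounds for submodular welfare maximization and GAP. \emph{SIAM Journal on Computing}, 39(6), 2010.

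\bibitem{Dob11} S.~Dobzinski. An impossibility result for truthful combinatorial auctions with submodular valuations. In \emph{STOC}, 2011. arXiv:1011.1830.

\bibitem{Dob16} S.~Dobzinski. Breaking the logarithmic barrier for truthful combinatorial auctions with submodular bidders. In \emph{STOC}, 2016. arXiv:1602.05914.

\bibitem{DD09} S.~Dobzinski and S.~Dughmi. On the power of randomization in algorithmic mechanism design. In \emph{FOCS}, 2009. arXiv:0904.4193.

\bibitem{DNS06} S.~Dobzinski, N.~Nisan, and M.~Schapira. Truthful randomized mechanisms for combinatorial auctions. In \emph{STOC}, 2006.

\bibitem{DV12} S.~Dobzinski and J.~Vondr\'ak. The computational complexity of truthfulness in combinatorial auctions. In \emph{EC}, 2012. arXiv:1202.2789.

\bibitem{DRY11} S.~Dughmi, T.~Roughgarden, and Q.~Yan. From convex optimization to randomized mechanisms: Toward optimal combinatorial auctions. In \emph{STOC}, 2011. arXiv:1103.0040.

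\bibitem{DV11} S.~Dughmi and J.~Vondr\'ak. Limitations of randomized mechanisms for combinatorial auctions. In \emph{FOCS}, 2011.

\bibitem{FGL15} M.~Feldman, N.~Gravin, and B.~Lucier. Combinatorial auctions via posted prices. In \emph{SODA}, 2015.

\bibitem{KRTV13} T.~Kesselheim, K.~Radke, A.~T\"onnis, and B.~V\"ocking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. In \emph{ESA}, 2013.

\bibitem{LS11} R.~Lavi and C.~Swamy. Truthful and near-optimal mechanism design via linear programming. \emph{Journal of the ACM}, 58(6), 2011.

\bibitem{LLN06} B.~Lehmann, D.~Lehmann, and N.~Nisan. Combinatorial auctions with decreasing marginal utilities. \emph{Games and Economic Behavior}, 55(2), 2006.

\bibitem{RS26} A.~Rubinstein and S.~Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517, 2026.

\bibitem{Sri08} A.~Srinivasan. Budgeted allocations in the full-information setting. In \emph{APPROX}, 2008.

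\bibitem{VA97} W.~F.~J. Verhaegh and E.~H.~L. Aarts. A polynomial-time algorithm for knapsack with divisible item sizes. \emph{Information Processing Letters}, 62(4), 1997.

\end{thebibliography}

\appendix

\section{Efficient Computation of Demand Sets}\label{app:demand}

We prove Lemma~\ref{lem:demand}. It rests on the known fact that the knapsack problem is easy when the item sizes divide each other~\cite{VA97}. We include the short argument for powers of two.

\smallskip\noindent\textbf{The Knapsack Subroutine:}
We are given items with non-negative profits and sizes in $\{1,2,4,\dots\}$, and an integer capacity $P\ge0$. If $P=0$, we return the empty set. Otherwise, sort the items of size $1$ by non-increasing profit. By an exchange argument, we may assume that an optimal solution uses a prefix of this list.

Suppose first that $P$ is odd. If the list is non-empty, then some optimal solution contains its first item, since a solution without items of size $1$ has even total size and leaves room for it. We take this item, remove it from the list, and decrease $P$ by one. If the list is empty, then every solution has even total size, and we just decrease $P$ by one.

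Now $P$ is even. If the list has odd length, append an item of size $1$ and profit $0$. A solution that uses a prefix of odd length has room for the next item, so some optimal solution uses a prefix of even length. We may therefore merge consecutive pairs of the list into items of size $2$. We then halve all sizes and the capacity, and repeat. The number of items does not grow from one round to the next, and there are at most $1+\log_2P$ rounds.

\begin{proof}[Proof of Lemma~\ref{lem:demand}]
We drop the index $i$. The marginal value of an item $j$ is at most $a_j$, so we can discard all items with $a_j\le p_j$. Among the remaining items, we take all those of price zero and subtract their values from the cap. Let $B$ be the residual cap. If $B\le0$, we stop.

Otherwise, we rescale all values, all prices and $B$ by a common power of two so that the remaining prices lie in $\{1,2,4,\dots\}$. We have to maximize $\min\{B,a(T)\}-p(T)$ over sets $T$ of remaining items. If their total value is less than $B$, we take all of them.

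If their total value is at least $B$, let $P^*\ge1$ be the smallest price of a set $T$ with $a(T)\ge B$. We find $P^*$, and a set $T_1$ attaining it, by binary search, using the subroutine with profits $a_j$ and sizes $p_j$. The set $T_1$ has utility $B-P^*$, and no set of price at least $P^*$ does better.

Every set $T$ of price less than $P^*$ has $a(T)<B$, so its utility is $\sum_{j\in T}(a_j-p_j)$. We find the best such set $T_2$ by one more call of the subroutine, with profits $a_j-p_j$ and capacity $P^*-1$. The better of $T_1$ and $T_2$, together with the free items taken earlier, is a demand set, and it contains only items with $a_j>p_j$. All numbers involved have polynomial bit length.
\end{proof}

\end{document}
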